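\documentclass{amsart}
\usepackage{amssymb,amsmath}

\title[The log canonical ring of the moduli space of curves]
{Generators and relations for the log canonical ring\\ of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ms}{\overline{\mathcal{M}}}
\newcommand{\Mc}{\overline{M}}

\begin{document}

\begin{abstract}
Let $R_{g,n}$ be the log canonical ring of the moduli space of complex curves
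of genus $g\ge 2$ with $n$ marked points. We prove that the largest degree of
a minimal generator of $R_{g,n}$ is $\exp((1+o(1))\sqrt{2g\log g})$, uniformly
in $n$, and we bound the degrees of all syzygies independently of $n$. For
large $g$ we deduce that every positive Cartier multiple of the log canonical
class embeds $\Mc_g$ as a projectively normal variety whose ideal is generated
by quadrics. The main geometric step is a lower bound for the degree of an
arbitrary subvariety of $\Mc_g$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Ms_{g,n}$ be the stack of stable $n$-pointed curves of genus $g$ over
$\C$, with boundary divisor $\delta$ and coarse space $\Mc_{g,n}$. The line
bundle $L=K+\delta$ is ample, so the \emph{log canonical ring}
\[
R=R_{g,n}=\bigoplus_{d\ge 0}R_d, \qquad R_d=H^0(\Ms_{g,n},L^d)
\]
is a projective coordinate ring for $\Mc_{g,n}$. Choose a minimal graded space
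$V_{\min}$ of generators of $R$, and let $\beta(g,n)$ be its top degree. The
\emph{$i$th syzygies} of $R$ are the elements of
$\Tor_i^{\Sym V_{\min}}(R,\C)$. For $i=1$ these are the minimal relations.

For points on a line, the degrees in a presentation of the moduli space do not
grow with the number of points. The coordinate ring of the GIT quotient is
generated in lowest degree by Kempe's theorem. Howard, Millson, Snowden and
Vakil \cite{HMSV1} showed that its relations are quadratic, apart from the
Segre cubic. In \cite{HMSV2} they showed that the set of primes which must be
inverted in their presentation can also be taken independent of $n$. Keel and
Tevelev \cite{KT} proved that $R_{0,n}$ is generated in degree one with
quadratic relations.

We ask what remains of this picture when the line is replaced by a varying
curve of genus $g\ge2$. Effective freeness theorems \cite{AS,Ko} can be applied
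to a Cartier multiple of $L$, but the resulting bounds grow with $n$ and are
at least exponential in $g$. We know of no earlier bound independent of $n$,
and of no earlier determination of the growth in $g$, even for $n=0$. Our main
result supplies both.

\begin{theorem}[Main theorem]
\label{main}
There are integers $b_g$, for $g\ge2$, with $\log b_g\sim\sqrt{2g\log g}$ and
the following property. For every $n\ge0$, the ring $R_{g,n}$ is generated in
degrees at most $b_g$, and its $i$th syzygies have degree at most $(i+1)b_g$.
The bound for generators is sharp: as $g\to\infty$,
\[
\log\beta(g,n)\sim\sqrt{2g\log g}\qquad\text{uniformly in $n$.}
\]
\end{theorem}

The Cartier index of $L$ on the coarse space is much larger than $b_g$. This
lets us recover the genus zero behavior. Say that $L^k$ gives a
\emph{quadratic embedding} if it descends to a very ample line bundle on
$\Mc_{g,n}$, the embedding is projectively normal, and its homogeneous ideal is
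generated by quadrics.

\begin{theorem}
\label{quad}
(a) If $g$ is sufficiently large, then every positive power of $L$ which
descends to a line bundle on $\Mc_g$ gives a quadratic embedding.\\
(b) For each $g\ge2$ there is an integer $k_g$ such that $L^k$ gives a
quadratic embedding of $\Mc_{g,n}$ for all $n$ and all positive multiples $k$
of $k_g$.
\end{theorem}

To produce sections of a power of $L$ by the method of Angehrn and Siu, one
needs to know that subvarieties have large degree. On a stack these degrees
are only rational numbers, and automorphism groups of stable curves can be
exponentially large in $g$. The geometric heart of the paper is that the loss
is nevertheless polynomial.

\begin{theorem}
\label{vol}
There is an absolute constant $c$ such that every irreducible closed
subvariety $Z\subset\Mc_g$ of dimension $r$ satisfies
$(L^r\cdot Z)\ge(cg^{13})^{-r}$.
\end{theorem}

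In \S\ref{s:red} we reduce Theorem~\ref{main} to three propositions about a
single fiber of $\Ms_{g,n}\to\Ms_g$. These are proved in
\S\S\ref{s:vol}--\ref{s:group}, the first of them together with
Theorem~\ref{vol}. Theorem~\ref{quad} is deduced in \S\ref{s:quad}.

\begin{remark}
Several steps have precedents. For curves meeting the interior of $\Mc_g$,
lower bounds of the kind in Theorem~\ref{vol} are due to Liu and Tan
\cite{Liu,LT}, and Lemma~\ref{thick} is an algebraic form of their bounds on
fractional Dehn twist coefficients. In \S\ref{s:tower} we combine Green's
approach to syzygies through diagonals \cite{Gr} with the tower of forgetful
maps used in \cite{KT}. In \S\ref{s:group} we use Schmid's reduction
inequalities \cite{Sc}, and pass from the Hilbert ideal to syzygies following
Derksen \cite{De} and Chardin--Symonds \cite{CS}.
\end{remark}

\subsection{Possible refinements of Theorems~\ref{main} and~\ref{quad}}

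We leave the following points open.
\begin{itemize}
\item Our proofs use Kawamata--Viehweg vanishing and are confined to
characteristic zero. By analogy with \cite{HMSV2}, one may hope that
Theorem~\ref{main} holds after inverting an integer depending only on $g$.
\item We do not know whether, for large $g$, the least Cartier multiple of $L$
gives a quadratic embedding of $\Mc_{g,n}$ for every $n$.
\item We have not tried to optimize the exponent $13$ in Theorem~\ref{vol}.
\end{itemize}

\section{Background}

From now on $g\ge2$ and $N=3g-3$. All implied constants are absolute. We often
omit pullbacks from the notation.

\subsection{Curves and divisor classes}
\label{ss:classes}

A \emph{component} of a stable pointed curve will mean a component of its
normalization. Its \emph{special points} are the markings and the preimages of
nodes. If a component $v$ has genus $h_v$ and $s_v$ special points, put
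$m_v=2h_v-2+s_v>0$. Then $\sum m_v=2g-2+n$ and $s_v\le3m_v$. By the
Riemann--Hurwitz formula, at most $42m_v$ automorphisms of $v$ preserve its
set of special points.

On $\Ms_{h,s}$ we have
\[
\kappa=12\lambda-\delta+\textstyle\sum\psi_i, \qquad L=\kappa+\lambda.
\]
The class $\kappa$ is ample, while $\lambda$ and $\psi_i$ are nef. So is
$\kappa-\psi_i$, which is zero or the pullback of $\kappa$ under a forgetful
map. Both $\kappa$ and $\lambda$ are additive under gluing. See \cite{ACG} for
these facts.

The fiber of $L$ at $x=(C,x_1,\dots,x_n)$ is
$\det H^0(C,\omega_C^2(\sum x_i))$. We write $e(x)$ for the order of the
character by which $\Aut(x)$ acts on it. Every element of $R_d$ vanishes at
$x$ unless $e(x)\mid d$. The bundle $L^k$ descends to $\Mc_{g,n}$ exactly when
$k$ is divisible by every $e(x)$.

\subsection{Towers of nodal curves}
\label{ss:towers}

By a \emph{toroidal pair} $(T,\partial T)$ we mean a normal Gorenstein
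projective variety with a reduced divisor, analytically locally isomorphic to
a toric variety with its boundary. Then $\partial T$ is Cartier, and
$(T,\Theta)$ is klt whenever $\Theta$ is $\Q$-Cartier, is supported on
$\partial T$ and has coefficients in $[0,1)$. Taking
$\Theta=(1-\epsilon)\partial T$ in the Kawamata--Viehweg theorem
\cite[Thm.~2.17]{Ko} gives:
\begin{itemize}
\item[(V)] If $\mathcal N$ is a line bundle and $\mathcal N-(K_T+\partial T)$
is ample, then $\mathcal N$ has no higher cohomology, and no higher direct
images under maps to projective varieties.
\end{itemize}

Suppose $\pi\colon T'\to T$ is a projective family of connected nodal curves,
smooth away from $\partial T$, and $\Sigma$ is a disjoint union of sections in
the smooth locus. Near a node, $T'$ is given by $xy=t$ with $t$ a monomial.
Hence $T'$ is toroidal with boundary $\pi^{-1}(\partial T)+\Sigma$, and
\begin{equation}
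\label{adj}
K_{T'}+\partial T'=\pi^*(K_T+\partial T)+\omega_\pi(\Sigma).
\end{equation}
We call a composite of such maps a \emph{tower}.

By Looijenga \cite{Lo}, there is a finite map $Y_0\to\Ms_g$ from a smooth
projective variety with normal crossing boundary, which over the interior is an
\'etale Galois cover. Let $\Gamma$ be its group. Put
\[
Y_i=Y_0\times_{\Ms_g}\Ms_{g,i}, \qquad Y=Y_n .
\]
The map $\pi_i\colon Y_i\to Y_{i-1}$ is a family of stable $(i-1)$-pointed
curves, so $f\colon Y\to Y_0$ is a tower. The class $L_i=K_{Y_i}+\partial Y_i$
is the pullback of the log canonical class of $\Ms_{g,i}$. We write $L=L_n$, so
that $R_d=H^0(Y,L^d)^\Gamma$.

Let $\Psi_i$ be the bundle $\omega_{\pi_i}(\Sigma)$ on $Y_i$. Its cube is
relatively very ample, and $\pi_{i*}\Psi_i^3$ is a nef vector bundle by the
semipositivity theorem for families of stable pairs \cite[Thm.~1.11]{Fu}. In
particular $\Psi_i$ is nef. By \eqref{adj} we have
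$L_i=L_0+\Psi_1+\dots+\Psi_i$, so $L-L_0$ and $L-\Psi_i$ are nef.

For $d\ge2$ put $E_d=f_*L^d$, and for $d<2$ put $E_d=0$. By (V), each $E_d$ is
a vector bundle on $Y_0$ without higher cohomology, and its formation commutes
with base change.

\subsection{Koszul homology}

Let $M$ be a graded module over a graded ring $S$, and let $V$ be a finite
dimensional graded vector space with a graded linear map to $S_+$. Write
$t_i(V;M)$ for the top degree of $\Tor_i^{\Sym V}(M,\C)$, the $i$th homology of
the Koszul complex $\bigwedge^\bullet V\otimes M$. We use two standard facts.
\begin{itemize}
\item[(K1)] If the image of $V'$ in $S$ contains that of $V$, and $V'$ lives in
degrees at most $D$, then
$t_i(V';M)\le\max_{j\le i}\,(t_j(V;M)+(i-j)D)$.
\item[(K2)] Let $\mathcal K_\bullet$ be a complex of coherent sheaves on $Y_0$
which is exact in positions $i,\dots,i+N$, and suppose that
$H^s(\mathcal K_{i+s+1})=0$ for $1\le s\le N$. Then
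$H^0(\mathcal K_\bullet)$ is exact in position $i$.
\end{itemize}
For (K1), the Koszul complex on the image of $V$ is a summand of that on $V$,
and adjoining one element replaces a Koszul complex by a mapping cone. For
(K2), break the complex into short exact sequences and use $\dim Y_0=N$.

\section{Reduction of Theorem~\ref{main} to
Propositions~\ref{lift}--\ref{group}}
\label{s:red}

Here we derive the main theorem from three statements about the fibers of $f$.
We pass from the fibers to the total space on $Y_0$ rather than on $Y$, which
is why the dimension of $Y$ never enters.

\subsection{The three propositions}

Fix $y\in Y_0$. Let $C$ be the corresponding stable curve, and let
$G\subset\Aut(C)$ be the image of the stabilizer $\Gamma_y$. Put
\[
A=\bigoplus_{d\ge2}A_d, \qquad A_d=E_d\otimes\C(y)=H^0(f^{-1}(y),L^d).
\]
We regard $A$ as a module over $\C\oplus A$. Since $f$ and $L$ are pulled back
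from the moduli stacks, $\Gamma_y$ acts on $A$ through $G$.

\begin{proposition}
\label{lift}
There is an integer $k_0=O(g^{15})$, independent of $n$ and $y$, such that
$R_d\to A_d^G$ is surjective for all $d\ge k_0$.
\end{proposition}

\begin{proposition}
\label{fiber}
For $k\ge5$ and $j\ge0$ we have $t_j(A_k;A)\le2k(j+1)$.
\end{proposition}

\begin{proposition}
\label{group}
There are integers $\tau_g$ with $\log\tau_g\le(1+o(1))\sqrt{2g\log g}$ and the
following property. Let $G$ be a group of automorphisms of a stable curve of
genus $g$, let $U$ be a finite dimensional representation of $G$, and put
$P=\Sym U$. Then
\[
t_i\Bigl(\bigoplus_{1\le j\le\tau_g}P_j^G;\,P\Bigr)\le2\tau_g(i+1).
\]
\end{proposition}

\subsection{The upper bound}
\label{ss:upper}

Put $k=\max(k_0,5)$, $D=k\tau_g$ and $V=\bigoplus_{k\le d\le D}R_d$. Let
$P=\Sym A_k$, with $A_k$ in degree $k$, and let $V_y$ be the sum of the
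$(\Sym^jA_k)^G$ for $1\le j\le\tau_g$. By Proposition~\ref{fiber}, the $j$th
term of the minimal free resolution of $A$ over $P$ is generated in degrees at
most $2k(j+1)$. Applying Proposition~\ref{group} to each term gives
\[
t_i(V_y;A)\le\max_{j\le i}\bigl(2k(j+1)+2D(i-j+1)\bigr)\le2D(i+2).
\]
By Proposition~\ref{lift}, the image of $V$ in $A$ contains that of $V_y$. So
(K1) gives $t_i(V;A)\le2D(i+2)$, for every $y$.

Now let $d>2D(i+N+2)$, and consider the degree $d$ part of the Koszul complex
of $V$ on $\bigoplus E_\bullet$. It is a complex of vector bundles on $Y_0$
without higher cohomology. In positions at most $i+N$ it is exact on every
fiber, and hence exact. Apply (K2) and take $\Gamma$-invariants. The result is
\begin{equation}
\label{tbound}
t_i(V;R)\le2D(i+3g-1).
\end{equation}

Set $b_g=6gD$, so that $\log b_g\le(1+o(1))\sqrt{2g\log g}$. The case $i=0$ of
\eqref{tbound} shows that $V'=\bigoplus_{1\le d\le b_g}R_d$ generates $R$, and
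(K1) gives $t_i(V';R)\le(i+1)b_g$. The space $V'$ contains $V_{\min}$ and
generates the same ideal, so the Koszul homology of $V_{\min}$ is a summand of
that of $V'$. This proves the upper bounds in Theorem~\ref{main}.

\subsection{The lower bound}

\begin{lemma}
\label{tails}
Let $p_1,\dots,p_s\ge19$ be distinct primes with $\sum(p_i-1)/2\le g-2$. For
each $n$ there is a point $x$ of $\Ms_{g,n}$ such that $p_1\cdots p_s$ divides
$e(x)$.
\end{lemma}

\begin{proof}
For a prime $p=2h+1\ge19$, let $X_p$ be the genus $h$ curve $w^2=z^p-1$, and
let $\sigma$ multiply $z$ by a primitive $p$th root of unity $\zeta$. A basis
of $H^0(X_p,\omega^2(\infty))$ is
\[
z^j(dz/w)^2\quad(0\le j\le2h-2),\qquad wz^j(dz/w)^2\quad(0\le j\le h-2).
\]
So $\sigma$ has determinant $\zeta^a$, where
\[
a=\sum_{j=2}^{p-1}j+\sum_{j=2}^{h}j\equiv\frac{p^2-17}{8}\not\equiv0\pmod p.
\]
Attach the curves $X_{p_i}$, at their points $\infty$, to a smooth $n$-pointed
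curve of genus $g-\sum(p_i-1)/2$. Call the result $x=(C,x_1,\dots,x_n)$. Extend
the automorphism $\sigma$ of $X_{p_i}$ by the identity. The sections of
$\omega_C^2(\sum x_j)$ supported on $X_{p_i}$ form the space just considered,
and $\sigma$ acts trivially on the quotient by this subspace. Hence
$p_i\mid e(x)$.
\end{proof}

Some generator of $R$ is nonzero at $x$, and its degree is a multiple of
$e(x)$. Thus $\beta(g,n)\ge e(x)$ for every $x$. Apply the lemma to all the
primes in $[19,X]$, with $X$ as large as is allowed. By the prime number
theorem $X^2/(2\log X)\sim2g$, and the logarithm of the product of these primes
is asymptotic to $X\sim\sqrt{2g\log g}$. Theorem~\ref{main} therefore follows
from the three propositions.

\section{Proof of Theorem~\ref{vol} and Proposition~\ref{lift}}
\label{s:vol}

We show that on any complete curve in $\Mc_g$, either a new node appears or two
Weierstrass or special points collide, and that each such event contributes a
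definite amount to the degree of $L$. Theorem~\ref{vol} follows by induction on
the dimension.

\subsection{The thickness of a node}

In a family of curves over $\C[[u]]$, a node with local equation $xy=u^j$ has
\emph{thickness} $j$.

\begin{lemma}
\label{thick}
Consider a stable curve of genus $g$ over $\C[[u]]$ with an unordered set $S$
of markings, and put $m=2g-2+|S|$. Suppose its generic fiber is isomorphic to
its conjugate under $u\mapsto\zeta u$, where $\zeta$ is a primitive $\rho$th
root of unity. Then every node of finite thickness has thickness at least
$\rho/(3\cdot42^2m^3)$.
\end{lemma}

\begin{proof}
By uniqueness of stable models, the isomorphism extends to a semilinear
automorphism $\sigma$ of the family. The nodes of the special fiber have at
most $3m$ branches in all. So a power of $\sigma$ with exponent at most $3m$
fixes the given node and its two branches. A further power, with exponent at
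most $(42m)^2$, is the identity on the components containing these branches.
Call the resulting element $\sigma^b$.

The smoothing parameter of the node transforms, to leading order, like the
product of the cotangent lines of the two branches. Hence $\sigma^b$ multiplies
it by a unit congruent to $1$ modulo $u$. This parameter is a unit times
$u^j$, so $\zeta^{bj}=1$ and $bj\ge\rho$.
\end{proof}

\subsection{Complete curves in $\Mc_g$}

Call a point of the normalization of a stable curve \emph{distinguished} if it
lies over a node or is a Weierstrass point of a component of genus at least
two. Let $\nu$ count the nodes and let $\nu'$ count the distinguished points.
These are constructible functions on $\Mc_g$.

Let $B\to\Mc_g$ be a nonconstant map from a smooth irreducible projective
curve. If $\nu$ is not constant on $B$, let $J\subset B$ be the set where $\nu$
differs from its generic value. If $\nu$ is constant, define $J$ in the same
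way using $\nu'$.

\begin{lemma}
\label{jump}
We have $0<|J|\le cg^{13}\deg_BL$, for an absolute constant $c\ge1$.
\end{lemma}

\begin{proof}
Choose a finite cover $B'\to B$, of degree $e$ say, which carries a family of
stable curves inducing the given map. Take it so large that the components and
the distinguished points of the geometric generic fiber are defined over
$\C(B')$. Normalizing along the nodes of the generic fiber gives generically
smooth families $\mathcal C_v\to B'$ of stable $s_v$-pointed curves of genus
$h_v$. Let $\kappa_v$, $\lambda_v$, $\delta_v$ be the degrees of the
corresponding classes. Then
\[
e\deg_BL=\sum_v(\kappa_v+\lambda_v).
\]

Let $b'\in B'$ have ramification index $\rho$ over $B$. Since the moduli map
factors through $B$, the generic fiber over the completion at $b'$ becomes
isomorphic to its conjugate after a further ramified extension. Such an
extension does not change the ratio of a thickness to $\rho$, and any
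isomorphism preserves the distinguished points. So Lemma~\ref{thick} applies at
$b'$, with or without the Weierstrass points added as markings. Note that the
indices $\rho$ over a given point of $B$ sum to $e$.

First suppose that $\nu$ is not constant, so that $J\ne\emptyset$. The sum
$\sum\delta_v$ is the total thickness of the nodes which do not persist in the
generic fiber. Lemma~\ref{thick}, with $S=\emptyset$, gives
$e|J|\le O(g^3)\sum\delta_v$. By \S\ref{ss:classes} we have
$\delta_v\le12\lambda_v+s_v\kappa_v$, and $s_v\le2g$. Thus
$|J|\le O(g^4)\deg_BL$.

Now suppose that $\nu$ is constant, so that every $\mathcal C_v\to B'$ is
smooth. If $h_v\le1$ then $\kappa_v=\lambda_v=0$, because $M_{0,s}$ and
$M_{1,s}$ contain no complete curves. Fix $v$ with $h=h_v\ge2$. Let $\omega$ be
the relative canonical class of $\mathcal C_v$, and put $a=h(h+1)/2$. The
distinguished points extend to sections $P$, which satisfy
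$-P^2=\omega\cdot P\ge0$. We have $\omega^2=12\lambda_v$, and
$\kappa_v-\omega^2$ is the sum of $\omega\cdot P$ over the $s_v$ marked
sections.

The Wronskian vanishes on no fiber. Its divisor is therefore $\sum w_PP$, where
$w_P\ge0$ is the generic Weierstrass weight. This divisor has class $a\omega$
minus the pullback of the Hodge class, and $\sum w_P=2(h-1)a$. Intersecting it
with $P$ and with $\omega$ gives
\begin{align}
(a+w_P)\,\omega\cdot P&=\lambda_v+\sum_{Q\ne P}w_Q\,P\cdot Q,\label{W1}\\
\sum_Pw_P\,\omega\cdot P&=(12a-2h+2)\lambda_v.\label{W2}
\end{align}

If the distinguished sections are pairwise disjoint, then
$\omega\cdot P\le\lambda_v/a$ by \eqref{W1}. Then \eqref{W2} gives
$(12a-2h+2)\lambda_v\le(2h-2)\lambda_v$. This forces $\lambda_v=0$, and then
$\kappa_v=0$. As $L$ is ample, this cannot happen for all $v$. Since the
preimage of $J$ is exactly the set of points over which two distinguished
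sections meet, $J$ is nonempty.

The marked sections are disjoint, so if two distinguished sections meet then
one of them has positive weight. By \eqref{W2} we have
$\sum w_P\,\omega\cdot P\le a\omega^2$, and hence
$\sum\omega\cdot P\le a\kappa_v$. Summing \eqref{W1} over $P$ now bounds the
sum over pairs of distinct sections:
\begin{equation}
\label{W3}
\sum_{\{P,Q\}}P\cdot Q\le(a^2+a)\kappa_v=O(g^4)\kappa_v.
\end{equation}

Let $b'$ lie over $J$. Mark, on the generic fiber of the original family, the
distinguished points which do not lie over nodes. There are at most $g^3-g$ of
them. Where distinguished sections meet over $b'$, the stable model of this
marked curve has a new rational component. It is attached at a node whose
thickness is the least local intersection number of two of those sections.
Lemma~\ref{thick}, with $m=O(g^3)$, shows that this number is at least
$\rho/O(g^9)$. Summing over $b'$ and using \eqref{W3} gives
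$e|J|\le O(g^{13})\sum\kappa_v$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vol}]
We use induction on $r$, the case $r=0$ being trivial. Let $\widetilde Z$ be
the normalization of $Z$, and choose $t$ with $L^t$ very ample on $\Mc_g$. Cut
$\widetilde Z$ by the pullbacks of $r-1$ general members of $|L^t|$. This gives
a smooth irreducible curve $B$ with $\deg_BL=t^{r-1}(L^r\cdot Z)$.

Consider the closure of the locus in $\widetilde Z$ where $\nu$ differs from
its generic value. If it has a component of codimension one, let $F$ be the
union of such components. Otherwise $\nu$ is constant on $B$, and we define $F$
in the same way using $\nu'$. As $B$ is general, $J=B\cap F$. By
Lemma~\ref{jump}, $F$ is nonempty.

Let $Z'\subset Z$ be the image of a component of $F$. It has dimension $r-1$,
and by Bertini's theorem $|J|\ge t^{r-1}(L^{r-1}\cdot Z')$. Lemma~\ref{jump}
now gives $(L^{r-1}\cdot Z')\le cg^{13}(L^r\cdot Z)$.
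\end{proof}

\subsection{Lifting invariants from a fiber}

We use Koll\'ar's form of the Angehrn--Siu construction \cite[Thm.~6.4]{Ko}.
Let $(X,\Delta)$ be a projective klt pair of dimension $N$, let $H$ be an ample
$\Q$-divisor, and let $x\in X$. Suppose that $(H^r\cdot Z)>\binom{N+1}{2}^r$
for every irreducible $Z\ni x$ of dimension $r>0$. Then there is an effective
$\Q$-divisor $B\equiv H$ such that $x$ is an isolated point of the non-klt
locus of $(X,\Delta+B)$.

\begin{proof}[Proof of Proposition~\ref{lift}]
Let $k_1$ be the least integer exceeding $cg^{13}\binom{N+1}{2}$, and put
$k_0=k_1+2$. Choose a rational $0<\epsilon<1$ such that $L+\epsilon\,\partial Y$
is ample. Let $p\colon Y_0\to\Mc_g$ be the quotient map, and define $\Delta$ by
\[
p^*(K_{\Mc_g}+\Delta)=K_{Y_0}+(1-\epsilon)\partial Y_0.
\]
Then $\Delta$ is effective. Being klt is preserved in both directions by finite
crepant maps \cite[Prop.~5.20]{KM}, so $(\Mc_g,\Delta)$ is klt.

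By Theorem~\ref{vol}, Koll\'ar's theorem applies with $H=k_1L$ and $x=p(y)$.
Put $\Theta=(1-\epsilon)\partial Y_0+p^*B$. The points of the orbit $\Gamma y$
are isolated points of the zero scheme of the multiplier ideal
$\mathcal J(\Theta)$. It suffices to show that
\begin{equation}
\label{nadel}
H^1(Y_0,E_d\otimes\mathcal J(\Theta))=0\qquad(d\ge k_0).
\end{equation}
Indeed, $H^0(E_d)$ then surjects onto the sum of the fibers of $E_d$ over
$\Gamma y$, and we may take $\Gamma$-invariants.

Let $\mu\colon Y_0'\to Y_0$ be a log resolution of $\Theta$, and let
$f'\colon Y'\to Y_0'$ be the pullback of the tower $f$. Then $Y'$ is toroidal,
when $Y_0'$ is given the boundary formed by $\mu^{-1}(\Theta)$ and the
exceptional divisors. By base change and local vanishing
\cite[Thm.~9.4.1]{La}, the group in \eqref{nadel} is $H^1(Y',\mathcal N)$,
where
\[
\mathcal N=dL+K_{Y_0'/Y_0}-\lfloor\mu^*\Theta\rfloor.
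\]
Write $\partial Y=f^*\partial Y_0+\Sigma$. By \eqref{adj} we have
$K_{Y'/Y_0'}+\Sigma=L-L_0$, and so
\[
\mathcal N\equiv K_{Y'}
+\bigl((1-\epsilon)\Sigma+f'^*\{\mu^*\Theta\}\bigr)
+\bigl((d-1)L-k_1L_0+\epsilon\,\partial Y\bigr).
\]
The first bracket is supported on the boundary of $Y'$. Its coefficients lie in
$[0,1)$, because $f'$ is flat with reduced fibers. The second bracket is
$L+\epsilon\,\partial Y$ plus a nef class, so it is ample on $Y$, and nef and
big on $Y'$. Kawamata--Viehweg vanishing gives \eqref{nadel}.
\end{proof}

\section{Proof of Proposition~\ref{fiber}}
\label{s:tower}

We cut out the diagonal of $Y\times_{Y_0}Y$ one marked point at a time. Put
$T_i=Y\times_{Y_i}Y$, so that $T_n\subset T_{n-1}\subset\dots\subset T_0$ and
$T_n$ is the diagonal. For $1\le i\le n$, let $\mathcal I_i$ be the ideal of
$T_i$ in $T_{i-1}$. Put $W_i=\Proj\Sym\mathcal I_i$, and write $q$ and $q'$ for
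its two projections to $Y$.

\begin{lemma}
\label{blow}
(a) The derived pushforward of $\cO(1)$ from $W_i$ to $T_{i-1}$ is
$\mathcal I_i$.\\
(b) The map $q$ is a tower, and
$K_{W_i}+\partial W_i=q^*L+q'^*(L-L_{i-1})$.\\
(c) The class $\cO(1)+3q^*L+3q'^*L$ is nef.
\end{lemma}

\begin{proof}
The ideal $\mathcal I_i$ is the flat pullback of the ideal $\mathcal D$ of the
diagonal in $Y_i\times_{Y_{i-1}}Y_i$. This ideal is invertible except where the
diagonal passes through a node. There the fiber product is the hypersurface
$x'y'=xy$ in a relative plane over $Y_i$ with coordinates $x',y'$. The ideal
$\mathcal D$ has generators $u=x-x'$ and $v=y-y'$, with relations
\[
yu+x'v=0,\qquad y'u+xv=0.
\]
These two equations cut out $\PP(\mathcal D)=\Proj\Sym\mathcal D$ as a complete
intersection in the product of the relative plane with $\PP^1$. Pushing forward
their Koszul complex, twisted by $\cO(1)$, proves (a).

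In the charts $v=1$ and $u=1$, the equations reduce to $y'u=-x$ and $x'v=-y$.
So $\PP(\mathcal D)\to Y_i$ is a family of nodal curves, obtained by inserting
a line at each node through which the diagonal passes. It has the same
sections as before, and its dualizing sheaf is the pullback of the original
one. The second projection $\PP(\mathcal D)\to Y_i$ sends the interior to the
interior. Now $W_i$ is obtained by pulling this family back to $Y$, and then
pulling back the tower $Y\to Y_i$ along the second projection. So $q$ is a
tower, and \eqref{adj} shows that its relative log canonical class is
$q'^*(\Psi_i+\dots+\Psi_n)$. This is (b).

Finally, $\Psi_i^3$ is relatively very ample, so the diagonal is cut out by
$2\times2$ minors. That is, $\mathcal D\otimes(\Psi_i^3\boxtimes\Psi_i^3)$ is a
quotient of the pullback of the nef bundle $\bigwedge^2\pi_{i*}\Psi_i^3$. Hence
$\cO(1)+3q^*\Psi_i+3q'^*\Psi_i$ is nef. Since $L-\Psi_i$ is nef, (c) follows.
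\end{proof}

\begin{proof}[Proof of Proposition~\ref{fiber}]
Let $\mathcal K$ be the complex $[f^*E_k\to L^k]$ on $Y$, in cohomological
degrees $0$ and $1$. We claim that
\begin{equation}
\label{relvan}
R^sf_*(\mathcal K^{\otimes p}\otimes L^a)=0
\qquad\text{for $s>0$, $p\ge1$ and $a\ge3p+2$.}
\end{equation}
The complex $\mathcal K$ is the derived pushforward, along the first
projection, of the ideal of $T_n$ in $T_0$ twisted by $L^k$ on the second
factor. By Lemma~\ref{blow}(a) it is an iterated extension of the complexes
$\mathcal K_i=Rq_*(\cO(1)\otimes q'^*L^k)$. So we may replace
$\mathcal K^{\otimes p}$ by the derived tensor product of
$\mathcal K_{i_1},\dots,\mathcal K_{i_p}$.

Let $W$ be the fiber product of the $W_{i_j}$ over $Y$, with respect to $q$.
Write $q_j$ and $\cO_j(1)$ for the map $q'$ and the bundle $\cO(1)$ of the
$j$th factor. By the K\"unneth formula, we must show that
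\[
\mathcal N=aq^*L+\sum_{j=1}^p\bigl(kq_j^*L+\cO_j(1)\bigr)
\]
has no higher direct images on $Y_0$. By Lemma~\ref{blow}(b), $W$ is toroidal.
Since $a\ge3p+2$ and $k\ge5$, the class $\mathcal N-(K_W+\partial W)$ is the
sum of a nef class and
\[
\Bigl(q^*L+\sum_jq_j^*L\Bigr)+\sum_j\bigl(\cO_j(1)+3q^*L+3q_j^*L\bigr).
\]
The first term is the pullback of an ample class on $Y^{p+1}$. The second is
relatively ample over $Y^{p+1}$, and nef by Lemma~\ref{blow}(c). Their sum is
therefore ample, and (V) proves \eqref{relvan}.

The complex $\bigwedge^p\mathcal K$ is a summand of $\mathcal K^{\otimes p}$.
The derived pushforward of $\bigwedge^p\mathcal K\otimes L^a$ is
\[
\textstyle\bigwedge^pE_k\otimes E_a\to\bigwedge^{p-1}E_k\otimes E_{a+k}
\to\dots\to E_{a+pk}\to0.
\]
By \eqref{relvan}, this bounded complex of vector bundles is exact except at
its first term. It therefore remains so on the fiber at $y$. Taking $p=j+1$, we
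find that the $j$th Koszul homology of $A_k$ on $A$ vanishes in degrees
$d\ge(j+1)(k+3)+2$. As $k\ge5$, the proposition follows.
\end{proof}

\section{Proof of Proposition~\ref{group}}
\label{s:group}

For a finite group $G$, let $\tau(G)$ be the least $\tau$ such that
$\mathfrak a^\tau\subset\mathfrak a^GS$ for every commutative $\C$-algebra $S$
with an action of $G$ and every $G$-stable ideal $\mathfrak a$. Noether's bound
$\tau(G)\le|G|$ is too weak for us, so we break $G$ into abelian pieces. The
following inequalities are standard; compare \cite{Sc}.

\begin{lemma}
\label{schmid}
(a) If $H$ is normal in $G$ then $\tau(G)\le\tau(H)\tau(G/H)$.\\
(b) For any subgroup $H$ we have $\tau(G)\le[G:H]\,\tau(H)$.\\
(c) If $G$ is abelian of exponent $e$ then $\tau(G)\le e(1+\log|G|)$.
\end{lemma}

\begin{proof}
For (a), apply the definition to $H$ acting on $S$ and then to $G/H$ acting on
$S^H$. For (b), put $t=[G:H]$. An element $z\in\mathfrak a^H$ is a root of
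$\prod_{\gamma\in G/H}(X-\gamma z)$, so $z^t\in\mathfrak a^GS$. Polarizing gives
$(\mathfrak a^H)^t\subset\mathfrak a^GS$. For (c), any sequence of
$\lfloor e(1+\log|G|)\rfloor$ characters has a nonempty subsequence with
trivial product, by the theorem of van Emde Boas and Kruyswijk
\cite[Thm.~1.1]{AGP}. Apply this to a product of eigenvectors.
\end{proof}

\begin{lemma}
\label{noether}
If $G$ is a group of automorphisms of a stable curve of genus $g$, then
$\log\tau(G)\le(1+o(1))\sqrt{2g\log g}$.
\end{lemma}

\begin{proof}
Put $\ell=84(g-1)$. For $K\subset G$ and a component $v$, let $K(v)$ be the
subgroup of $K$ fixing $v$ pointwise. The orbit of $v$ has at most
$(2g-2)/m_v$ members, so
\begin{equation}
\label{index}
[K:K(v)]\le\ell.
\end{equation}

\emph{Step 1: a solvable subgroup.}
Order the components $v_1,v_2,\dots$ so that each one after the first is joined
to an earlier one by a node. Put $H_j=G(v_1)\cap\dots\cap G(v_j)$ and $H=H_1$.
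The group $H_j$ preserves $v_{j+1}$ and fixes a point on it. Hence
$H_j/H_{j+1}$ is cyclic, of order at most $42m_{v_{j+1}}\le\ell$. Thus $H$ is
solvable and $\log|H|=O(g)$. By \eqref{index} and Lemma~\ref{schmid}(b), it is
enough to bound $\tau(H)$.

\emph{Step 2: the large primes.}
Let $\pi$ be the set of primes exceeding $\sqrt\ell$, and let $Q$ be a Hall
$\pi$-subgroup of $H$. By \eqref{index}, each index $[Q:Q(v)]$ is $1$ or a
prime. So $Q$ has squarefree exponent. Moreover, either $Q$ preserves $v$ and
acts on it through a cyclic group, or every element of $Q$ preserving $v$ fixes
it pointwise. In both cases, if the commutator subgroup of $Q$ preserves $v$
then it fixes $v$ pointwise. By induction on $j$, it lies in every $H_j$. Hence
$Q$ is abelian.

A prime $p$ dividing $|Q|$ divides the order of some $H_j/H_{j+1}$, and
distinct primes belong to distinct values of $j$. The component $v=v_{j+1}$,
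with its special points removed, then has an automorphism of order $p$. The
Riemann--Hurwitz formula reads
\[
0<m_v/p=2h'-2+s'+r'(1-1/p),
\]
where the quotient has genus $h'$, with $s'\ge1$ punctures and $r'$ branch
points. Either $h'\ge1$ or $s'+r'\ge3$, and in both cases $m_v\ge p-3$. So the
sum of the primes dividing $|Q|$ is at most $(2+o(1))g$. By Landau's theorem,
distinct primes with sum at most $X$ have product at most
$\exp((1+o(1))\sqrt{X\log X})$. Lemma~\ref{schmid}(c) now gives
\begin{equation}
\label{tauQ}
\log\tau(Q)\le(1+o(1))\sqrt{2g\log g}.
\end{equation}

Let $H'=O_{\pi'}(H)$ and $H''/H'=O_\pi(H/H')$. By the Hall--Higman lemma
\cite[Lemma~1.2.3]{HH}, $H''/H'$ contains its centralizer in $H/H'$. It lies in
the image of $Q$, which is abelian, so it equals that image. Thus
$H''/H'\cong Q$, and neither $|H'|$ nor $|H/H''|$ has a prime factor in $\pi$.
By \eqref{tauQ} and Lemma~\ref{schmid}(a), it remains to show that
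$\log\tau(K)=O(\sqrt g)$ for $K=H'$ and for $K=H/H''$.

\emph{Step 3: the remaining primes.}
A transitive solvable group of degree at most $\ell$ embeds in an iterated
wreath product of primitive solvable groups, the product of whose degrees is at
most $\ell$. A primitive solvable group of degree $d$ has order at most $d^4$
\cite{Pa,Wo}. Using composition series of the primitive factors, we obtain a
subnormal series of the transitive group whose $j$th factor is an elementary
abelian $p_j$-group, where $\prod p_j\le\ell^4$. It has at most $4\log_2\ell$
steps, and at most $11$ of them have $p_j>\ell^{1/3}$.

By \eqref{index}, $H$ embeds in a direct product of such transitive groups.
After inserting trivial steps, all of their series follow one pattern: twelve
blocks of $\lceil4\log_2\ell\rceil$ steps involving only primes at most
$\ell^{1/3}$, separated by eleven unrestricted steps. Take the product of these
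series and pass to the subquotient $K$. We get a subnormal series of $K$ with
$O(\log g)$ abelian factors of squarefree exponent. Eleven of them involve only
primes at most $\ell^{1/2}$, and the others only primes at most $\ell^{1/3}$.
Since $\sum_{p\le X}\log p=O(X)$, Lemma~\ref{schmid} gives
\[
\log\tau(K)\le O(g^{1/2})+O(g^{1/3}\log g)=O(\sqrt g).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{group}]
Let $\tau=\tau_g$ be the maximum of $\tau(G)$ over the groups in
Lemma~\ref{noether}. On the projective space $\Proj P$ consider the sequence
\[
0\to\mathcal F\to\bigoplus_{1\le j\le\tau}P_j^G\otimes\cO(-j)\to\cO\to0.
\]
By the definition of $\tau$, the map on the right is surjective on sections
after twisting by $\cO(\tau)$. The long exact sequence then shows that the
vector bundle $\mathcal F$ is $(\tau+1)$-regular. Regularity of vector bundles
on projective space is subadditive under tensor products
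\cite[Prop.~1.8.9]{La}, so $\bigwedge^{i+1}\mathcal F$ is
$(i+1)(\tau+1)$-regular. In degree $d\ge(i+1)(\tau+1)$, the $i$th Koszul
homology embeds in $H^1((\bigwedge^{i+1}\mathcal F)(d))$, which is zero.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Proof of Theorem~\ref{quad}}
\label{s:quad}

We apply Lemma~\ref{veronese} of the appendix. Since $L$ is ample, $L^k$ gives
a quadratic embedding as soon as $\bigoplus_jR_{jk}$ is generated by $R_k$ with
quadratic relations.

For (b), take $V$ and $D$ as in \S\ref{ss:upper}. By \eqref{tbound} we may take
$T=b_g$. Any multiple of $D!$ which is at least $2DT+8D^4$ serves as $k_g$.

For (a), let $n=0$ and let $I$ be the least common multiple of the $e(x)$. By
Lemma~\ref{tails}, $I$ is divisible by every prime in $[19,2g-3]$. Hence
\[
\log I\ge(2+o(1))g.
\]
For large $g$, a suitable product of these primes is a divisor $I_0$ of $I$
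with $k_0\le I_0\le2gk_0$. Let $V$ be the sum of the spaces $R_d$, where $d$
runs through the numbers $\lcm(e(x),I_0)$. These degrees divide $I$. They are
at most $D=2gk_0b_g$, since $e(x)\le\beta(g,0)\le b_g$.

By Proposition~\ref{lift}, the elements of $V$ have no common zero on $Y_0$.
Their Koszul complex of sheaves is therefore exact. By (K2), $t_0(V;R)$ and
$t_1(V;R)$ are at most $T=(N+2)D+1$. Now $\log(2DT+8D^4)=o(g)$. So for large
$g$, Lemma~\ref{veronese} applies to every positive multiple of $I$. \qed

\appendix
\section{Veronese subrings}

\begin{lemma}
\label{veronese}
Let $R$ be a finitely generated graded $\C$-algebra with $R_0=\C$. Let
$V\subset R_+$ be a graded subspace in degrees at most $D$, and suppose that
$t_0(V;R)$ and $t_1(V;R)$ are at most $T$. Let $k\ge2DT+8D^4$ be divisible by
every degree occurring in $V$. Then $\bigoplus_jR_{jk}$ is generated by $R_k$,
and its ideal of relations is generated by quadrics.
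\end{lemma}

\begin{proof}
Choose a homogeneous basis of $V$ and put $P=\Sym V$, with the induced grading.
For a monomial $u$, let $u_d$ be the number of its factors of degree $d$,
counted with multiplicity. Call $d$ \emph{plentiful} in $u$ if $u_d\ge2D$. We
first prove:
\begin{itemize}
\item[$(*)$] If $D^3\le t\le\deg u-2D^3$, and $t$ is a multiple of the greatest
common divisor of the plentiful degrees, then $u$ has a divisor of degree $t$.
\end{itemize}
For plentiful $d$, let $y_d$ range over the integers in $[D,u_d-D]$. The sum
$\sum y_dd$ runs from at most $D^3$ to at least $\deg u-2D^3$, in steps of size
at most $D$. So we can arrange that $r=t-\sum y_dd$ lies in $[0,D)$. Let $d_0$
be the largest plentiful degree. A shortest sequence of plentiful degrees with
sum congruent to $r$ modulo $d_0$ has fewer than $d_0$ terms, none equal to
$d_0$. Correcting by a multiple of $d_0$, we get $r=\sum z_dd$ with
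$|z_d|\le D$. Taking $y_d+z_d$ factors of each plentiful degree proves $(*)$.
Note that the divisibility condition always holds for $t=k$.

For $0\le a\le T$, put $M_a=\bigoplus_{j\ge1}P_{jk-a}$, graded by $j$. We claim
that, over $\Sym P_k$, this module is generated in degree one with relations in
degree two. Generation follows from $(*)$. For the relations, fix a monomial
$u$ of degree $jk-a$ with $j\ge3$. Form the graph whose vertices are the
divisors of $u$ of degree $k$, with $w$ joined to $w'$ when $ww'$ divides $u$.
The part of the first Koszul homology belonging to $u$ vanishes if this graph
is connected.

Put $\theta=T+2D^3$. If $w$ and $w'$ share a factor of degree at least
$\theta$, then $u/\lcm(w,w')$ has degree at least $k+2D^3$. By $(*)$, they have
a common neighbor.

Now let $w$ and $w'$ be arbitrary vertices. Choose $d$ with $dw_d\ge k/D$, and
a divisor $s$ of $w$, composed of variables of degree $d$, with
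$\theta\le\deg s<\theta+D$. Choose $d'$ and $s'$ for $w'$ in the same way, and
put $v=\lcm(s,s')$. Since $k/D-\deg v\ge2D^2$, both $d$ and $d'$ are plentiful
in $u/v$. Also $k-\deg v$ is a multiple of $\gcd(d,d')$. Applying $(*)$ to
$u/v$ gives a vertex $w''$ divisible by $v$. It shares a factor of degree at
least $\theta$ with each of $w$ and $w'$. So the graph is connected, and the
claim is proved.

By hypothesis, $R$ has a presentation by free $P$-modules generated in degrees
at most $T$. Hence $M=\bigoplus_{j\ge1}R_{jk}$ is the cokernel of a map between
direct sums of modules $M_a$. It follows that $t_0(P_k;M)\le1$ and
$t_1(P_k;M)\le2$. By (K1), the same bounds hold with $R_k$ in place of $P_k$.
Since $M$ is the irrelevant ideal of $\bigoplus_jR_{jk}$, the lemma follows.
\end{proof}

\end{document}
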